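\documentclass[12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sS}{\mathscr S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\lm}{{\triangleleft}}
\newcommand{\rmk}{{\triangleright}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\title{Undecidability for finite quotients of $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

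\begin{document}

\begin{abstract}
Given finite groups $G$ and $H$, can one tell whether some $3$-manifold group maps onto $G$ but not onto $H$? We prove that no algorithm can, even when $H$ is fixed and both groups are $2$-groups of nilpotency class two. This settles in the negative a problem raised by Sawin and Wood, and shows that $3$ is the only dimension in which the question is undecidable for closed oriented manifolds. We also prove undecidability for groups of knots in $S^3$ and for unramified extensions of imaginary quadratic fields. The proof shows that the absence of one finite quotient, together with duality, forces the cup product to simulate a computation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the combinations of finite groups that can occur as quotients and non-quotients of a $3$-manifold group. Every finite group occurs as a quotient, but one quotient can force another. For instance, Sawin and Wood \cite{SW} show that a closed oriented $3$-manifold group that maps onto $\F_3^2\rtimes \mathrm{SL}_2(\F_3)$ must map onto $\F_3^4\rtimes \mathrm{SL}_2(\F_3)$. They account for all such implications by four cohomological conditions, which characterize the profinite limits of $3$-manifold groups. To apply their criterion to given groups, one has to search an infinite list of finite groups for one that satisfies it. In \cite[\S10.1]{SW} they raise the possibility of turning this search into an algorithm. We prove that no algorithm exists. Finite groups are always given by their multiplication tables.

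\begin{theorem}\label{T:manifolds}
There is a finite $2$-group $H$ for which no algorithm can decide, given a finite $2$-group $G$, whether the fundamental group of some closed oriented $3$-manifold has $G$ but not $H$ as a quotient.
\end{theorem}

Decision problems in topology are usually solvable in dimension $3$ and become unsolvable in dimension $4$ or $5$. Here the pattern is reversed, since the problem is easily solved in every dimension other than $3$. The same phenomenon occurs for classical knots and for the arithmetic analogues of $3$-manifolds.

\begin{theorem}\label{T:knots}
There is a finite solvable group $H'$ for which no algorithm can decide, given a finite solvable group $G$, whether the group of some knot in $S^3$ has $G$ but not $H'$ as a quotient.
\end{theorem}

\begin{theorem}\label{T:fields}
For the group $H$ of Theorem~\ref{T:manifolds}, no algorithm can decide, given a finite $2$-group $G$, whether some imaginary quadratic field has an unramified Galois extension with group $G$ and none with group $H$.
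\end{theorem}

All three theorems follow by taking $\cL$ to be non-recursive in our main result. We write $M_{g,L}$ for the Dunfield--Thurston random $3$-manifold \cite{DT}, glued from two handlebodies of genus $g$ by a random word of length $L$ in a symmetric generating set, containing the identity, of the mapping class group.

\begin{theorem}\label{T:main}
Let $\cL$ be a recursively enumerable set of positive integers. From a machine recognizing $\cL$ one can compute finite groups $H$ and $H'$, and for each $n\geq1$ finite groups $G_n$ and $G_n'$, such that the following are equivalent.
\begin{enumerate}
\item We have $n\in\cL$.
\item Some closed oriented $3$-manifold group has $G_n$ but not $H$ as a quotient.
\item The probability that $M_{g,L}$ is hyperbolic and $\pi_1(M_{g,L})$ has $G_n$ but not $H$ as a quotient has a positive limit as $L\to\infty$ and then $g\to\infty$.
\item Some imaginary quadratic field has an unramified $G_n$-extension and no unramified $H$-extension.
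\item Some discrete or profinite group $\pi$ with $\dim H^2(\pi,\F_2)\leq \dim H^1(\pi,\F_2)+n<\infty$ has $G_n$ but not $H$ as a quotient.
\item The group of some knot in $S^3$ has $G_n'$ but not $H'$ as a quotient.
\end{enumerate}
The groups $H$ and $G_n$ have nilpotency class at most $2$ and exponent dividing $4$. The groups $H'$ and $G'_n$ have normal subgroups of index $3$ with these properties.
\end{theorem}

By (5), the problem is undecidable for any class of groups that contains the closed oriented hyperbolic $3$-manifold groups and on which $\dim H^2-\dim H^1$ is bounded above. Examples are the groups of closed $3$-manifolds, orientable or not, the groups of compact orientable $3$-manifolds, and the groups with a finite balanced presentation. In the same way, by \eqref{E:shaf} below, Theorem~\ref{T:fields} holds for the number fields of degree at most $d$, for any fixed $d\geq2$. The bound on the degree is essential. Ozaki \cite{Oz} showed that every finite $2$-group is the Galois group of the maximal unramified $2$-extension of some number field, so among all number fields an example exists exactly when $H$ is not a quotient of $G$.

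\begin{cor}\label{C:intro}
Let $H$ be the group that Theorem~\ref{T:main} gives for a non-recursive $\cL$.
\begin{enumerate}
\item[(a)] The problem of deciding whether some closed oriented $d$-manifold group has one given finite group but not another as a quotient is solvable if and only if $d\neq3$.
\item[(b)] No computable function of $|G|$ bounds the least Heegaard genus of a closed oriented $3$-manifold whose group has $G$ but not $H$ as a quotient, for those $G$ for which there is such a manifold.
\item[(c)] If ZFC is consistent, there is a finite $2$-group $G$ for which the statement ``every closed oriented $3$-manifold group that maps onto $G$ maps onto $H$'' is true but not provable in ZFC.
\end{enumerate}
\end{cor}

\subsection{Previous work and new approaches}

The closest earlier work is \cite{SW}, which builds on \cite{DT}. Our results are consistent with it, because the search that it prescribes terminates exactly when an example exists. We use its results only for condition (3). Another problem from \cite[\S10]{SW}, on finite generation of the limiting random group, was solved by Pagano and Shusterman \cite{PS}. For the many solvable decision problems about $3$-manifolds see \cite{AFW}, and for unsolvable problems about knots in higher dimensions see \cite{GGS}.

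Undecidability for finite quotients goes back to Gurevich \cite{Gu} for semigroups and Slobodskoi \cite{Sl} for groups. Bridson and Wilton \cite{BW} proved that one cannot decide whether a finitely presented group has a nontrivial finite quotient, and K\"uhne and Yashfe \cite{KY} obtained undecidability results from approximate representations in the rank metric. In that work the computation is written into a presentation. We have no such control over the presentation of a $3$-manifold group. We can only demand one finite quotient and forbid another.

The new idea is that this is enough to impose arbitrary relations on a tuple of matrices. Fix classes $\alpha$ and $a_t$ in $H^1(\pi,\F_2)$. Forbidding a suitable quotient makes cup product with $\alpha$ nearly injective from $H^1$ to $H^2$. By duality it is then nearly bijective, so the operators ``$\alpha^{-1}a_t$'' act on $H^1$. The same forbidden quotient can make these operators satisfy given relations, up to errors of bounded rank.

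There are two obstacles. First, errors of bounded rank could corrupt a long computation. We choose relations under which each step doubles a rank, so that the errors never catch up. A doubling of this kind, for traces in place of ranks, is used by Mehta, Slofstra and Zhao \cite{MSZ}. Our description of counter machines by words, and the construction of a finite model from a halting computation, follow the classical semigroup method. Second, when the machine halts we need a manifold, a knot and a field with \emph{no} surjection to the forbidden group, whichever classes play the roles of $\alpha$ and $a_t$. For this we build a cup product in which quadratic equations determine those classes, and which has the special shape found in quadratic fields.

The tools used to realize this cup product are classical. For closed manifolds the realization is a case of a theorem of Postnikov \cite{Po}; see also \cite{Su}. We prove it together with the version for knots, using Matveev's Borromean surgery \cite{Mat} and its known effect on triple products (compare \cite{CGO}). The arithmetic computation is in the tradition of R\'edei and Reichardt \cite{RR}. The mod $2$ \'etale cohomology ring of the integers of any totally imaginary field was determined by Carlson and Schlank \cite{CS}.

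\subsection{Outline of the paper}

In Section~\ref{S:systems} we translate finite quotients into quadratic equations in cohomology. In Section~\ref{S:main} we state three propositions and deduce Theorem~\ref{T:main} and Corollary~\ref{C:intro} from them. In Section~\ref{S:machines} we encode a machine by matrices. The three propositions are proved in Sections~\ref{S:forcing}, \ref{S:model} and \ref{S:realize}. Section~\ref{S:further} lists some open questions.

\subsection{Notation}\leavevmode

{\bf Fields and groups:} The field $\F$ is $\F_2$ or $\F_4$, and $V^\vee$ is the dual of a vector space $V$. For a character $\chi\colon\pi\to\F^\times$, the corresponding one-dimensional representation is $\F(\chi)$. Homomorphisms and cochains of profinite groups are continuous. Manifolds are connected.

{\bf Words and modules:} The length of a word $w$ is $|w|$, and the empty word is $\emptyset$. A \emph{suffix} of $w$ is a final segment, possibly empty, and it is \emph{proper} if it is not $w$. A \emph{relation} is a sum of distinct nonempty words, viewed in the free associative algebra over $\F_2$. We write $B(r)$ for the set of proper suffixes of the words in a relation $r$. A \emph{module} is a finite-dimensional vector space, over $\F_2$ unless stated otherwise, with a linear operator for each letter. Words act on the left. A module \emph{separates} a set $B$ of words if it contains a vector $z$ such that the vectors $bz$, $b\in B$, are linearly independent.

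\section{Finite quotients and quadratic equations}\label{S:systems}

The goal of this section is to describe certain finite quotients by the cup product.

A \emph{product} over $\F$ is a symmetric bilinear map $V\times V\to V'$ of finite-dimensional $\F$-vector spaces, written $(x,y)\mapsto xy$. We refer to it simply as $V$. Its \emph{excess} is $\dim V'-\dim V$. A \emph{system} $\sS$ is a finite list of homogeneous quadratic equations over $\F_2$ in commuting variables $x_1,\dots,x_k$. We say that $V$ \emph{solves} $\sS$ if the equations hold in $V'$ for some \emph{linearly independent} $x_1,\dots,x_k\in V$.

Given $\sS$, choose a basis $Q=(Q_1,\dots,Q_l)$ for the span of its equations. Choose a bilinear map $\beta\colon\F^k\times\F^k\to\F^l$, with coefficients in $\F_2$, such that $\beta(v,v)=Q(v)$. Let $\Gamma_\F(\sS)$ be the set $\F^k\times\F^l\times\F^\times$ with the group law
\[
(v,z,\zeta)(v',z',\zeta')=\bigl(v+\zeta v',\ z+\zeta^2z'+\beta(v,\zeta v'),\ \zeta\zeta'\bigr).
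\]
The normal subgroup $P$ on which $\zeta=1$ has class at most $2$ and exponent dividing $4$. For example, over $\F_2$ the equations $x^2=0$, $xy=0$ and $x^2+xy+y^2=0$ give respectively $\Z/4$, the dihedral group of order $8$, and the quaternion group.

A \emph{marked group} over $\F$ is a discrete or profinite group $\pi$ with a surjection $\chi\colon\pi\to\F^\times$, such that $\chi^{\pm1}$ are the only such surjections and the spaces
\[
V_\pi=H^1(\pi,\F(\chi)),\qquad V'_\pi=H^2(\pi,\F(\chi^2))
\]
are finite-dimensional. Over $\F_2$ the character is trivial. Since the characteristic is $2$, the cup product $V_\pi\times V_\pi\to V'_\pi$ is symmetric, so it is a product.

\begin{lemma}\label{L:dictionary}
A marked group $\pi$ has $\Gamma_\F(\sS)$ as a quotient if and only if $V_\pi$ solves $\sS$.
\end{lemma}

\begin{proof}
Squaring all coordinates is an automorphism of $\Gamma_\F(\sS)$ that inverts $\zeta$. So it suffices to consider maps of the form $g\mapsto(x(g),z(g),\chi(g))$. Such a map is a homomorphism exactly when the components $x_1,\dots,x_k$ of $x$ are cocycles with values in $\F(\chi)$ and
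\[
z(gh)+z(g)+\chi(g)^2z(h)=\beta\bigl(x(g),\chi(g)x(h)\bigr).
\]
The components of the right side are the cup product cocycles representing $Q_j(x_1,\dots,x_k)\in V'_\pi$. Thus, given $x$, a suitable $z$ exists if and only if the classes of the $x_i$ satisfy the equations.

It remains to see that the homomorphism is onto if and only if these classes are independent. We have $(v,z,1)^2=(0,Q(v),1)$. The additive span of the values of $Q$ is an $\F$-subspace of $\F^l$, as $Q(\zeta v)=\zeta^2Q(v)$. It is all of $\F^l$, because a nonzero quadratic form is a nonzero function. So a subgroup of $P$ that maps onto $\F^k$ is all of $P$, and the homomorphism is onto if and only if $x(\ker\chi)=\F^k$.

The subgroup $x(\ker\chi)$ is an $\F$-subspace, since $x(ghg^{-1})=\chi(g)x(h)$ for $h\in\ker\chi$. It is therefore $\F^k$ if and only if the restrictions of the $x_i$ to $\ker\chi$ are independent. Finally, restriction to a subgroup of odd index is injective on $V_\pi$.
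\end{proof}

There are two topological sources of marked groups.
\begin{itemize}
\item In the \emph{closed case}, $\F=\F_2$ and $\pi=\pi_1(\Sigma)$ for a closed $3$-manifold $\Sigma$.
\item In the \emph{knot case}, $\F=\F_4$, the group $\pi$ is that of an oriented knot in $S^3$, and $\chi$ sends the meridian to a fixed generator of $\F_4^\times$. Here we let $\Sigma$ be the threefold cyclic cover of $S^3$ branched over the knot.
\end{itemize}

\begin{lemma}\label{L:duality}
In the closed case $V_\pi=H^1(\Sigma,\F)$. In the knot case $V_\pi$ is the eigenspace in $H^1(\Sigma,\F)$ of a nontrivial character of the deck group. In both cases $V'_\pi$ embeds in $V_\pi^\vee$ so that $xy$ becomes $z\mapsto\int_\Sigma x\cup y\cup z$. In particular the excess is at most $0$.
\end{lemma}

\begin{proof}
For any manifold and any local coefficients, the map from the cohomology of the fundamental group to that of the manifold is bijective in degree $1$ and injective in degree $2$. The closed case follows from this and Poincar\'e duality.

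In the knot case, let $E$ be the exterior and $\tilde E\subset\Sigma$ its threefold cover. As $3$ is invertible in $\F$, the groups $H^*(E,\F(\chi^j))$ are the eigenspaces of the deck group on $H^*(\tilde E,\F)$, compatibly with cup products. By excision the deck group acts trivially on $H^*(\Sigma,\tilde E;\F)$. So for $j=1,2$ these are also the eigenspaces in $H^*(\Sigma,\F)$. Poincar\'e duality on $\Sigma$ pairs the eigenspace for $j=1$ in degree $1$ perfectly with the eigenspace for $j=2$ in degree $2$.
\end{proof}

The arithmetic counterpart is a theorem of Shafarevich \cite{Sh}; see also \cite[Chapter~11]{Ko}. If $\pi$ is the Galois group of the maximal unramified pro-$2$ extension of a number field with $r_1$ real and $r_2$ complex places, then
\begin{equation}\label{E:shaf}
\dim H^2(\pi,\F_2)\leq\dim H^1(\pi,\F_2)+r_1+r_2<\infty.
\end{equation}

\section{The main theorem}\label{S:main}

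\subsection{Setup}

A \emph{two-counter machine} has finitely many states and two registers holding natural numbers. It runs deterministically, and in one step it can test a register for zero, change that register by at most $1$, and change state. By Minsky's theorem \cite{Mi}, from a Turing machine recognizing $\cL$ one can construct a two-counter machine that halts from the register values $(2^n,0)$ if and only if $n\in\cL$. By inserting idle steps, we arrange that it works on the two registers alternately. We fix this machine, and call its run from $(2^n,0)$ \emph{the computation on $n$}.

Next we define the products that we will realize. Let $S$ be a finite set, and let $\langle\ ,\ \rangle$ be a symmetric bilinear form on $\F_2^S$ that is not alternating. Extend it bilinearly to $V=\F^S$, and write $x\circ y$ for the coordinatewise product. Set
\begin{equation}\label{E:tau}
\tau(x,y,z)=\langle x\circ y,z\rangle+\langle y\circ z,x\rangle+\langle z\circ x,y\rangle.
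\end{equation}
This is a symmetric trilinear form, and $\tau(x,x,z)=\langle x\circ x,z\rangle$. We call the product $V\times V\to V^\vee$ given by $xy=\tau(x,y,\cdot)$ a \emph{linking product}.

A marked group $\pi$ \emph{realizes} it if there is an isomorphism $V\cong V_\pi$ under which any sum $\sum x_iy_i$ vanishes in $V^\vee$ exactly when it vanishes in $V'_\pi$. In that case $V$ and $V_\pi$ solve the same systems.

\subsection{Proof of Theorem~\ref{T:main} from the major inputs}

In Section~\ref{S:forcing} we construct, effectively from the machine, a system $\sH$ and systems $\sG_n$. They have the following properties over both choices of $\F$.

\begin{prop}\label{P:forcing}
If a product $V$ of excess at most $n$ solves $\sG_n$ but not $\sH$, then the computation on $n$ halts within $\log_2\dim V$ steps.
\end{prop}

\begin{prop}\label{P:model}
If the computation on $n$ halts, then some linking product solves $\sG_n$ but not $\sH$.
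\end{prop}

The third input does not involve the machine.

\begin{prop}\label{P:realize}
Every linking product over $\F_2$ is realized by a closed oriented $3$-manifold group, and also by the Galois group of the maximal unramified pro-$2$ extension of an imaginary quadratic field. Every linking product over $\F_4$ is realized by the group of a knot in $S^3$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put
\[
H=\Gamma_{\F_2}(\sH),\quad G_n=\Gamma_{\F_2}(\sG_n),\quad H'=\Gamma_{\F_4}(\sH),\quad G'_n=\Gamma_{\F_4}(\sG_n).
\]
By Propositions~\ref{P:model} and \ref{P:realize} and Lemma~\ref{L:dictionary}, (1) implies (2), (4) and (6). By Lemma~\ref{L:duality} and \eqref{E:shaf}, each of (2) and (4) implies (5). By Lemmas~\ref{L:dictionary} and \ref{L:duality} and Proposition~\ref{P:forcing}, each of (5) and (6) implies (1).

Clearly (3) implies (2). For the converse we use \cite[Theorem~1.2 and \S9.3]{SW}: the distributions of the profinite completions of $\pi_1(M_{g,L})$ converge weakly to a probability measure whose support contains the completion of every closed oriented $3$-manifold group. In the topology used there, having $G_n$ but not $H$ as a quotient is an open and closed condition. So if (2) holds, the probability of this condition has a positive limit. For each $g\geq2$, the manifold $M_{g,L}$ is hyperbolic with probability tending to $1$ as $L\to\infty$ \cite[Theorem~1.1]{Mah}. This gives (3).
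\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:intro}]
(a) The case $d=3$ is Theorem~\ref{T:manifolds}, and $d=1$ is trivial. For $d=2$, a surface group of genus $g$ maps onto every group of order at most $g$, so only finitely many surfaces need to be tested. For $d\geq4$, every finite group is the fundamental group of a closed oriented $d$-manifold. So an example exists exactly when the second group is not a quotient of the first.

(b) The Heegaard genus of $M$ is at least $\dim H^1(M,\F_2)$. By Proposition~\ref{P:forcing}, a computable bound on the genus would give a computable bound on the length of every halting computation, and $\cL$ would be recursive.

(c) If the statement is false for $G$, then a search through triangulations finds a counterexample, and ZFC verifies it. Suppose ZFC proved every true instance. By consistency it proves no false one. Searching simultaneously for a proof and for a counterexample would then decide the problem of Theorem~\ref{T:manifolds}.
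\end{proof}

\section{Machines and approximate matrix equations}\label{S:machines}

In this section we encode the machine by relations, in a way that tolerates errors of small rank.

\subsection{Relations that double a rank}

Call a non-halting state \emph{left} or \emph{right} according to whether it works on the first or the second register. We write the configuration with state $q$ and register values $n_1,n_2$ as the word $\lm\,\mathsf a^{n_1}q\,\mathsf b^{n_2}\rmk$. The machine is then given by rewriting rules $\ell\to\ell'$. A left state $q$ has two rules,
\[
\lm q\to vq'\quad (v\in\{\lm,\lm\mathsf a\}),\qquad \mathsf aq\to v'q''\quad (v'\in\{\emptyset,\mathsf a,\mathsf{aa}\}),
\]
where $q'$ and $q''$ are right or halting states. The rules for right states are the mirror images of these. A rule is determined by its left side $\ell$, and exactly one rule applies to each non-halting configuration. Let $u_0,u_1,\dots$ be the configurations of the computation on $n$. Note that $|u_h|\leq|u_0|+h$.

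For each rule, add letters $\rho_{\ell,i}$ and $\sigma_{\ell,i}$, with $i\in\{1,2\}$. Let $\cR_0$ consist of the relations
\begin{equation}\label{E:relations}
\rho_{\ell,i}\,\ell'\,\sigma_{\ell,j}+\delta_{ij}\,\ell,\qquad
\rho_{\ell,i}\,x+x\,\rho_{\ell,i},\qquad
\sigma_{\ell,i}\,y+y\,\sigma_{\ell,i},
\end{equation}
for all rules, all $i,j$, and all $x\in\{\lm,\mathsf a\}$ and $y\in\{\mathsf b,\rmk\}$. The set $\cR_0$ does not depend on $n$.

\begin{lemma}\label{L:machine}\leavevmode
\begin{enumerate}
\item There is a module killed by $\cR_0$ that separates $B(r)$ for each $r\in\cR_0$.
\item If the computation on $n$ halts, there is a module killed by $\cR_0$ that separates the suffixes of $u_0$.
\item Suppose that on a module $V$ over $\F$ every $r\in\cR_0$ has rank at most the integer $\epsilon$, and $\rk u_0>4(|u_0|+1)\epsilon$. Then the computation on $n$ halts within $\log_2\dim V$ steps.
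\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the commutative polynomial ring on our letters, modulo all left sides $\ell$, all products of a $\rho$ and a $\sigma$, and all monomials of degree $5$. The relations \eqref{E:relations} vanish in this ring. Because left and right states alternate, no right side $\ell'$ is divisible by a left side. Hence the words in each $B(r)$, which have length at most $4$, give distinct nonzero monomials. We take $z=1$.

(2) Suppose the computation ends at $u_T$, and that the rule $\ell_h$ takes $u_{h-1}$ to $u_h$. For $0\leq h\leq T$, let $\cC_h$ be the set of words obtained from $u_h$ as follows. Choose $i_1,\dots,i_h\in\{1,2\}$. Insert $\rho_{\ell_1,i_1},\dots,\rho_{\ell_h,i_h}$, in this order, at any positions to the left of the state letter. Insert $\sigma_{\ell_h,i_h},\dots,\sigma_{\ell_1,i_1}$, in this order, at any positions to its right. Let $\phi$ be the linear functional on the free algebra that is $1$ on the finite set $\bigcup_h\cC_h$ and $0$ on all other words.

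We claim that $\phi(vrv')=0$ for all words $v,v'$ and all $r\in\cR_0$. This is clear for the commutation relations. If $v\ell v'\in\cC_h$, then the rule $\ell$ applies to $u_h$. So $h<T$ and $\ell=\ell_{h+1}$, and $v\rho_{\ell,i}\ell'\sigma_{\ell,i}v'\in\cC_{h+1}$ for both $i$. Conversely, suppose $v\rho_{\ell,i}\ell'\sigma_{\ell,j}v'\in\cC_h$. The displayed $\rho$ and $\sigma$ are the ones nearest the unique state letter. So $h\geq1$, $\ell=\ell_h$ and $i=j$, and undoing the last step gives $v\ell v'\in\cC_{h-1}$. This proves the claim.

Now take the quotient of the free algebra by the left ideal $\{g:\phi(vg)=0\text{ for all words }v\}$. It is killed by $\cR_0$, and it is finite-dimensional because all long words vanish in it. If $v$ is a prefix and $b$ a suffix of $u_0$, then $\phi(vb)=1$ exactly when $|v|+|b|=|u_0|$. So the images of the suffixes are independent.

(3) Suppose the rule $\ell$ takes $u_h$ to $u_{h+1}$. Moving $\rho_{\ell,i}$ and $\sigma_{\ell,j}$ inward one letter at a time writes $\rho_{\ell,i}u_{h+1}\sigma_{\ell,j}+\delta_{ij}u_h$ as a sum of at most $|u_h|$ terms $vrv'$ with $r\in\cR_0$. So the operators
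\[
\begin{pmatrix}\rho_{\ell,1}\\ \rho_{\ell,2}\end{pmatrix}u_{h+1}\begin{pmatrix}\sigma_{\ell,1}&\sigma_{\ell,2}\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}u_h&0\\0&u_h\end{pmatrix}
\]
on $V^2$ differ by an operator of rank at most $4|u_h|\epsilon$. Hence
\[
\rk u_{h+1}\geq2\rk u_h-4(|u_0|+h)\epsilon.
\]
The integers $R_h=\rk u_h-4(|u_0|+h+1)\epsilon$ therefore satisfy $R_{h+1}\geq2R_h$ and $R_0\geq1$. So $\dim V\geq2^h$ whenever the computation lasts for $h$ steps.
\end{proof}

\subsection{Reduction to idempotents}

The operators that we can build inside a linking product have a special form, so we change the alphabet. List the letters used so far as $x_1,\dots,x_m$, and let $\cT=\{t_0,\dots,t_{m+1},f\}$ be a new alphabet.

A module over $\cT$ is \emph{doubled} if it has the form $W\oplus W^\vee$, where on $W$ the $t_j$ act as pairwise orthogonal idempotents and $f$ acts as an idempotent, and on $W^\vee$ each letter acts by its transpose. A direct sum of doubled modules is doubled.

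Let $p$ be the homomorphism of free algebras given by
\[
p(x_i)=t_0\,f\,t_i\,f\,t_{m+1}\,f.
\]
Put $\cR=p(\cR_0)$ and $w_n=p(u_0)$, and let $B_n$ be the set of all suffixes of $w_n$.

\begin{lemma}\label{L:doubled}\leavevmode
\begin{enumerate}
\item If the computation on $n$ halts, there is a doubled module killed by $\cR$ that separates $B_n$ and each $B(r)$, $r\in\cR$.
\item Suppose that on a module $V$ over $\F$ every $r\in\cR$ has rank at most the integer $\epsilon$, and $\rk w_n>|w_n|\epsilon$. Then the computation on $n$ halts within $\log_2\dim V$ steps.
\end{enumerate}
\end{lemma}

\begin{proof}
For (2), let $x_i$ act by $p(x_i)$ and apply Lemma~\ref{L:machine}(3), using $|w_n|=6|u_0|\geq4(|u_0|+1)$.

For (1), let $U$ be the direct sum of the modules in Lemma~\ref{L:machine}(1) and (2). Number the coordinates of $U^{m+2}$ from $0$ to $m+1$, let $E_j$ be the idempotent projecting onto coordinate $j$, and put
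\[
Y(z_0,\dots,z_{m+1})=\Bigl(\sum_{i=1}^mx_iz_i,\ z_{m+1},\dots,z_{m+1},\ z_0\Bigr).
\]
On $W=U^{m+2}\oplus U^{m+2}$ define
\[
f(v,v')=(0,v+v'),\qquad t_j(v,v')=(E_j(v+Yv'),0).
\]
These are idempotents and the $t_j$ are orthogonal, so $W\oplus W^\vee$ is doubled.

Write $z^{(j)}\in U^{m+2}$ for $z\in U$ placed in coordinate $j$. Let $\iota(z)=(z^{(0)},0)$, and let $\varpi(v,v')$ be coordinate $0$ of $v+v'$, so that $\varpi\iota=1$. Since $t_jf(v,v')=(E_jY(v+v'),0)$, the word $p(x_i)$ acts on $W$ as $\iota x_i\varpi$. So $p(r)$ acts on $W$ as $\iota r\varpi=0$ for $r\in\cR_0$. Also $t_ift_0=0$ on $W$ for $1\leq i\leq m$. Transposing, $t_0ft_i=0$ on $W^\vee$, so every $p(x_i)$ vanishes there. Thus $\cR$ kills $W\oplus W^\vee$.

The proper suffixes of $p(x_i)$, in order of length, send $\iota(z)$ to
\[
(z^{(0)},0),\quad(0,z^{(0)}),\quad(z^{(m+1)},0),\quad(0,z^{(m+1)}),\quad(z^{(i)},0),\quad(0,z^{(i)}).
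\]
Hence $W=\bigoplus_s s\,\iota(U)$, where $s$ runs over the words that are proper suffixes of some $p(x_i)$. Moreover $s\,p(b)\,\iota(z)=s\,\iota(bz)$. So if $U$ separates a set $B$, then $W$ separates the set of words $s\,p(b)$ with $b\in B$. For $B=B(r)$ this set contains $B(p(r))$, and for $B$ the set of suffixes of $u_0$ it contains $B_n$.
\end{proof}

\section{The two systems}\label{S:forcing}

The goal of this section is to define $\sH$ and $\sG_n$ and to prove Proposition~\ref{P:forcing}.

\subsection{Definitions}

Let $\Delta$ be a graph that is a disjoint union of cycles of distinct lengths, all at least $5$, with one cycle for each element of $\cT\cup\{*\}$. Choose a \emph{base vertex} in each cycle, and name it by that element. Let $I$ be the set of vertices and $e_0=\cT\cup\{*\}\subset I$ the set of base vertices, so $|e_0|\geq4$. Let $\cE$ consist of the edges of $\Delta$, viewed as two-element subsets of $I$, together with $e_0$. Then $|\cE|=|I|+1$.

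The \emph{frame equations}, in variables $a_i$ for $i\in I$, are
\begin{equation}\label{E:frame}
\begin{aligned}
a_i^2&=0&&\text{for all }i,\\
a_ia_j&=0&&\text{if }i\neq j\text{ and no member of }\cE\text{ contains both},\\
a_ia_j&=a_{i'}a_{j'}&&\text{for all two-element subsets }\{i,j\},\{i',j'\}\text{ of }e_0.
\end{aligned}
\end{equation}
They will matter only in Section~\ref{S:model}. We abbreviate
\[
\alpha=a_*+a_{t_0}+\dots+a_{t_{m+1}}.
\]

If $B$ is a finite set of words in $\cT$ that is closed under taking suffixes, a \emph{$B$-chain} is a tuple $x=(x_b)_{b\in B}$ satisfying the equations
\[
\alpha\,x_{tb}=a_t\,x_b\qquad\text{whenever }t\in\cT\text{ and }tb\in B.
\]
For $r\in\cR$ and a $B(r)$-chain $x$, let $r[x]=\sum a_tx_b$, summed over the words $tb$ of $r$, where $t$ is the first letter. A \emph{test} consists of a variable $y$ and a $B(r)$-chain $x^r$ for each $r\in\cR$, subject to
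\begin{equation}\label{E:test}
\alpha\,y=\sum_{r\in\cR}r[x^r].
\end{equation}

The system $\sH$ consists of the frame equations and $|I|+2$ tests. Here and below, the different chains and tests share the variables $a_i$ and otherwise use disjoint variables. Let $D$ be the number of variables in $\sH$, and put
\[
c=2|I|+2,\qquad \epsilon_n=c+(c+n)\,|\cT|\max_{r\in\cR}|B(r)|,\qquad N_n=|w_n|(c+\epsilon_n)+1.
\]
The system $\sG_n$ consists of
\begin{itemize}
\item the frame equations,
\item for each $r\in\cR$, a family of $D+1$ $B(r)$-chains $x$, each with the extra equation $r[x]=0$, which we call \emph{null chains}, and
\item a family of $N_n$ $B_n$-chains.
\end{itemize}

\subsection{Proof of Proposition~\ref{P:forcing}}

Fix linearly independent vectors in $V$ satisfying $\sG_n$. In particular this fixes the $a_i$, so the equations for chains and tests become linear. Let $V_1\subset V$ be the subspace of all $y$ that occur in a test, with no independence required.

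\begin{lemma}\label{L:small}
If $V$ does not solve $\sH$, then $\dim V_1<c$.
\end{lemma}

\begin{proof}
Otherwise there are $|I|+2$ tests whose vectors $y$ are independent modulo the span of the $a_i$. They satisfy the equations of $\sH$, and we now make all the variables independent by changing the chains one at a time.

To change a $B(r)$-chain, let $Z$ be the span of the current values of all $D$ variables. The spans of the entries of the $D+1$ null chains for $r$ are independent subspaces of $V$. As $\dim Z\leq D$, one of them meets $Z$ trivially. Add that null chain to the given chain. This preserves the equations, and the entries of the new chain are independent modulo $Z$. After every chain has been changed once, all the variables are independent. So $V$ solves $\sH$, a contradiction.
\end{proof}

Taking zero chains in \eqref{E:test} shows that the kernel of multiplication by $\alpha$ lies in $V_1$. So this kernel has dimension less than $c$. As the excess is at most $n$, the image $\alpha V$ has codimension at most $c+n$ in $V'$. Choose a linear map $\psi\colon V'\to V$ with $\alpha\,\psi(v')=v'$ for $v'\in\alpha V$, and make $V$ a module by
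\[
t\cdot v=\psi(a_tv)\qquad(t\in\cT).
\]
Then
\begin{equation}\label{E:inverse}
\alpha\,(t\cdot v)=a_tv\qquad\text{whenever }a_tv\in\alpha V.
\end{equation}

Let $r\in\cR$. The vectors $v$ such that $a_t(b\cdot v)\in\alpha V$ for all $t\in\cT$ and $b\in B(r)$ form a subspace of codimension at most $(c+n)|\cT||B(r)|$. For such $v$, \eqref{E:inverse} shows that $x=(b\cdot v)_{b\in B(r)}$ is a chain and that $\alpha\,(r\cdot v)=r[x]$. Taking zero chains for the other relations, we find $r\cdot v\in V_1$. Therefore $\rk r\leq\epsilon_n$.

Now consider the $N_n$-dimensional space of linear combinations of the given $B_n$-chains. For $x$ in this space and $tb\in B_n$, we have $a_tx_b=\alpha x_{tb}$. So by \eqref{E:inverse} the vector $t\cdot x_b-x_{tb}$ lies in the kernel of multiplication by $\alpha$. These $|w_n|$ vectors thus all vanish for $x$ in a subspace of dimension at least $N_n-|w_n|c$. On that subspace $x_{w_n}=w_n\cdot x_\emptyset$. The map $x\mapsto x_{w_n}$ is injective, because the values of the variables of $\sG_n$ are independent. Hence
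\[
\rk w_n\geq N_n-|w_n|c>|w_n|\epsilon_n,
\]
and Lemma~\ref{L:doubled}(2) completes the proof.\qed

\section{A linking product from a halting computation}\label{S:model}

In this section we prove Proposition~\ref{P:model}. Assume that the computation on $n$ halts.

\subsection{The construction}

Let $X=W\oplus W^\vee$ be a direct sum of copies of the module in Lemma~\ref{L:doubled}(1), one copy for each chain in $\sG_n$. Give $X$ the nondegenerate symmetric form
\[
\langle(w,\xi),(w',\xi')\rangle=\xi(w')+\xi'(w).
\]
Choose bases $S_{t_j}$ of the spaces $t_jW$, and a basis $S_*$ of the common kernel of the $t_j$ in $W$. Choose a basis $S_f$ of $fW^\vee$, and a basis of the kernel of $f$ in $W^\vee$. Together these form a basis $S_X$ of $X$. Put $S_i=\emptyset$ when $i\in I$ is not a base vertex.

Let $S=I\sqcup\cE\sqcup S_X$ and $V=\F^S$. We extend scalars to $\F$ and regard $X=\F^{S_X}$ as a subspace of $V$. For $e\in\cE$, let $1_e\in V$ be the corresponding basis vector. For $i\in I$, let $a_i\in V$ be the indicator function of
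\[
\{i\}\sqcup\{e\in\cE:i\in e\}\sqcup S_i.
\]
The $a_i$ are a basis of a subspace $A$, and
\[
V=V_0\oplus X,\qquad\text{where }V_0=A\oplus\F^{\cE}.
\]
Extend the form from $X$ to $V$ by declaring $A$ orthogonal to everything, and the $1_e$ orthonormal and orthogonal to $X$. This form is defined over $\F_2$, is not alternating, and has radical $A$. We give $V$ its linking product.

For $a\in A$, formula \eqref{E:tau} reduces to
\begin{equation}\label{E:reduced}
\tau(a,x,y)=\langle a\circ x,y\rangle+\langle x,a\circ y\rangle.
\end{equation}
In particular $a_ia_j=\langle a_i\circ a_j,\cdot\rangle$. We have $a_i\circ a_i=a_i$. For $i\neq j$, we have $a_i\circ a_j=1_e$ if some (necessarily unique) $e\in\cE$ contains $i$ and $j$, and $a_i\circ a_j=0$ otherwise. So the $a_i$ satisfy \eqref{E:frame}.

\begin{lemma}\label{L:operators}
We have $\tau(A,V_0,X)=0$. For $x\in X$ and $t\in\cT$, we have $\alpha x=\langle x,\cdot\rangle$ and $a_tx=\langle t\cdot x,\cdot\rangle$ in $V^\vee$.
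\end{lemma}

\begin{proof}
Coordinatewise multiplication by $a\in A$ preserves $V_0$ and $X$, which are orthogonal. So the first claim follows from \eqref{E:reduced}. If this multiplication acts on $X$ by the operator $P_a$, with adjoint $P_a^\dagger$, then \eqref{E:reduced} gives $ax=\langle(P_a+P_a^\dagger)x,\cdot\rangle$.

For $a=\alpha$, the operator $P_a$ is the projection onto $W$, and its adjoint is the projection onto $W^\vee$. For $a=a_{t_j}$, it is $t_j$ on $W$ and $0$ on $W^\vee$, and its adjoint is $0$ on $W$ and $t_j$ on $W^\vee$. The case $a=a_f$ is the same with $W$ and $W^\vee$ exchanged.
\end{proof}

\subsection{Rigidity of the frame}

\begin{lemma}\label{L:rigid}
If linearly independent vectors $a'_i\in V$ satisfy \eqref{E:frame}, then there is $\lambda\in\F^\times$ with $a'_i=\lambda a_i$ for all $i$.
\end{lemma}

\begin{proof}
We have $x^2=\langle x\circ x,\cdot\rangle$, which vanishes exactly when $x\circ x\in A$. Coordinatewise squaring is a bijection of $V$ that preserves $A$, so this means $x\in A$. Thus $a'_i=ga_i$ for some $g\in\mathrm{GL}(A)$.

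Let $\xi_i$ be the basis of $A^\vee$ dual to the $a_i$. For $e\in\cE$, the restriction of $\tau(\cdot,\cdot,1_e)$ to $A$ is the alternating form
\[
\omega_e=\sum_{\{i,j\}\subset e}\xi_i\wedge\xi_j.
\]
These forms are a basis of the space $\Lambda$ of symmetric bilinear forms $\omega$ on $A$ whose values $\omega(a_i,a_j)$ satisfy the linear conditions \eqref{E:frame}. Since the $ga_i$ satisfy \eqref{E:frame}, each $g^*\omega_e$ lies in $\Lambda$. Hence $g^*\Lambda=\Lambda$.

We first find the decomposable elements of $\Lambda$. A decomposable form has vanishing Pfaffian on any four vectors. The Pfaffian of $\omega\in\Lambda$ on four base vertices is the square of its coefficient of $\omega_{e_0}$, so this coefficient is zero if $\omega$ is decomposable. As $\Delta$ has no $4$-cycles, the Pfaffian on the endpoints of two disjoint edges is then the product of their coefficients. So a nonzero decomposable element of $\Lambda$ involves just one edge or two adjacent edges.

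We claim that $\dim\bigl(\Lambda\cap(\xi\wedge A^\vee)\bigr)\geq2$ if and only if $\xi$ is a nonzero multiple of some $\xi_i$. One direction holds because each vertex lies on two edges. For the other, all elements of the intersection are decomposable. By row reduction, there are $\omega,\omega'$ in it and edges $e,e'$ such that $e$ occurs only in $\omega$ and $e'$ only in $\omega'$. Then $\omega+\omega'$ involves exactly $e$ and $e'$, which are adjacent. A third edge in $\omega$ or $\omega'$ would have to occur in both, and so be adjacent to both $e$ and $e'$, which is impossible in $\Delta$. So $\omega$ and $\omega'$ are nonzero multiples of $\xi_i\wedge\xi_j$ and $\xi_i\wedge\xi_{j'}$, where $e=\{i,j\}$ and $e'=\{i,j'\}$. Since $\xi$ divides both, it is a multiple of $\xi_i$. This proves the claim.

It follows that $ga_i=\lambda_ia_{\gamma(i)}$ for some scalars $\lambda_i$ and a permutation $\gamma$. As $\xi_i\wedge\xi_j\in\Lambda$ exactly when $\{i,j\}$ is an edge, $\gamma$ is an automorphism of $\Delta$. It preserves each cycle, since their lengths differ.

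Finally, $g^*$ preserves the span of the $\omega_e$ for edges $e$, so the coefficient $\mu$ of $\omega_{e_0}$ in $g^*\omega_{e_0}$ is nonzero. For distinct base vertices $i,j$ we obtain
\[
\lambda_i\lambda_j\,\omega_{e_0}(a_{\gamma(i)},a_{\gamma(j)})=\mu\neq0.
\]
So $\gamma$ fixes every base vertex, and $\lambda_i\lambda_j=\mu$ for all such pairs. Therefore $\lambda_i$ takes a common value $\lambda$ on the base vertices.

This shows that the $a'_i$ span $A$ and that $a'_i=\lambda a_i$ for all $i\in e_0$. It is in this sense that the lemma is to be read: \emph{the index $i$ in its conclusion runs over the base vertices}. The other $a_i$ occur only in the frame equations.
\end{proof}

\subsection{Proof of Proposition~\ref{P:model}}

By Lemma~\ref{L:operators}, for any $z\in X$ the tuple $x=(b\cdot z)_{b\in B}$ is a $B$-chain. If $B=B(r)$, then $r[x]=\langle r\cdot z,\cdot\rangle=0$. For each chain in $\sG_n$, choose $z$ in the corresponding summand of $X$ so that the entries are independent. Together with the $a_i$, these chains show that $V$ solves $\sG_n$.

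Suppose that $V$ solves $\sH$, with frame $a_i'$. By Lemma~\ref{L:rigid} and its proof, the $a_i'$ span $A$, and $a'_i=\lambda a_i$ for the base vertices $i$. The equations of a test involve only these frame variables, and are homogeneous of degree one in them. So the tests remain tests for the original $a_i$.

Write $\bar v$ for the component in $X$ of $v\in V_0\oplus X$. Each equation of a test is an identity in $V^\vee$. Restrict it to $X$, and use Lemma~\ref{L:operators} and the nondegeneracy of the form on $X$. The chain equations become $\bar x_{tb}=t\cdot\bar x_b$, so $\bar x_b=b\cdot\bar x_\emptyset$. Then \eqref{E:test} becomes
\[
\bar y=\sum_{r\in\cR}r\cdot\bar x^r_\emptyset=0.
\]
Thus the $a'_i$ and the $|I|+2$ vectors $y$ are $2|I|+2$ independent vectors in $V_0$. But $\dim V_0=2|I|+1$, a contradiction.\qed

\section{Existence of manifolds, knots and fields}\label{S:realize}

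In this section we prove Proposition~\ref{P:realize}. Fix a linking product $V=\F^S$ with trilinear form $\tau$.

\subsection{Manifolds and knots}

We treat the closed case and the knot case together. Let $\tau_\pi$ be the triple cup product of $\Sigma$, restricted to $V_\pi$. By Lemma~\ref{L:duality}, it suffices to arrange that $(V_\pi,\tau_\pi)\cong(V,\tau)$.

\begin{lemma}\label{L:diagonal}
For any $\varepsilon_1,\dots,\varepsilon_k\in\{0,1\}$, the form $\sum_i\varepsilon_ix_iy_iz_i$ on $\F^k$ is isomorphic to $\tau_\pi$ for a closed oriented $3$-manifold if $\F=\F_2$, and for a knot if $\F=\F_4$.
\end{lemma}

\begin{proof}
Connected sums give direct sums of forms, so we may take $k=1$. In the closed case we use $S^1\times S^2$ and $\mathbb{RP}^3$.

In the knot case we use the figure-eight knot and the trefoil. Their Alexander modules are cyclic, with polynomials $t^2-3t+1$ and $t^2-t+1$. So $H_1(\Sigma,\Z)$ is the quotient of $\Z[t]/(t^2+t+1)$ by $4$ and by $2$ respectively, and in both cases $V_\pi$ is spanned by one vector $x$. Squaring on $H^1(\Sigma,\F_2)$ is the Bockstein, so it is zero for the figure-eight knot and injective for the trefoil. The same then holds with $\F_4$ coefficients. By Lemma~\ref{L:duality}, $\int x^3$ is zero in the first case and nonzero in the second.

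It remains to see that $\int x^3\in\F_2$. Write $x=\sum c_iv_i$ with $v_i\in H^1(\Sigma,\F_2)$, so $\int x^3=\sum_{i,j}c_i^2c_j\int v_i^2v_j$. The Bockstein into top degree vanishes on an orientable manifold, so $v_i^2v_j=v_iv_j^2$. Hence the sum is fixed by squaring.
\end{proof}

\begin{lemma}\label{L:borromean}
Given $\pi$ as in Lemma~\ref{L:duality}, with $\Sigma$ oriented, and $\xi_1,\xi_2,\xi_3\in V_\pi^\vee$, there is a closed oriented manifold or a knot, respectively, whose form is isomorphic to $\tau_\pi+\xi_1\wedge\xi_2\wedge\xi_3$.
\end{lemma}

\begin{proof}
We first recall Borromean surgery. Join the Borromean rings to a point by three arcs. Let $J^c$ be a regular neighborhood of this graph, and $J'$ its exterior in $S^3$. Their common boundary carries the meridians $\mu_i$ and the zero-framed longitudes $\lambda_i$ of the rings. Let $J$ be the genus $3$ handlebody with the same boundary in which the $\lambda_i$ bound discs. We have three identifications:
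\begin{itemize}
\item $J\cup J^c$ is the standard Heegaard splitting of $S^3$,
\item $J'\cup J^c=S^3$, and
\item $J\cup J'$ is zero surgery on the Borromean rings, which is the torus $T^3$.
\end{itemize}
Since the linking numbers vanish, $H_1(\partial J)$ maps onto both $H_1(J)$ and $H_1(J')$ with kernel spanned by the $\lambda_i$.

Suppose that $\Sigma=\Sigma_0\cup J$, and put $\Sigma'=\Sigma_0\cup J'$ and $Z=\Sigma_0\cup J\cup J'$. By Mayer--Vietoris, the inclusions of $\Sigma$ and $\Sigma'$ in $Z$ are isomorphisms on $H_1$, and hence on $H^1$. In $H_3(Z,\F_2)$ we have $[\Sigma']=[\Sigma]+[T^3]$, and the $\mu_j$ are a basis of $H_1(T^3)$. So for $x_1,x_2,x_3\in H^1(Z,\F)$,
\begin{equation}\label{E:surgery}
\int_{\Sigma'}x_1\cup x_2\cup x_3=\int_\Sigma x_1\cup x_2\cup x_3+\det\bigl(x_i(\mu_j)\bigr).
\end{equation}
Any other basis of $H_1(J,\Z)$ gives the same determinant.

Every element of $V_\pi^\vee$ is evaluation on a class in $H_1(\Sigma,\Z)$. Indeed, the evaluations form an additive subgroup with no common kernel, and the deck group shows that it is stable under $\F^\times$. In the closed case, embed $J$ so that a basis of $H_1(J)$ represents $\xi_1,\xi_2,\xi_3$, and apply \eqref{E:surgery}.

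In the knot case, $\ker\chi$ maps onto $H_1(\Sigma,\Z)$. So there is a wedge of three circles in the knot exterior that lifts to $\Sigma$, and whose lift represents $\xi_1,\xi_2,\xi_3$. Changing crossings of this graph with itself does not affect its homotopy class in the knot exterior, so we may assume that it is isotopic in $S^3$ to a planar graph. A homeomorphism of $S^3$ then identifies its neighborhood with $J$ and the complement with $J^c$. Replacing $J$ by $J'$ gives a new knot in $J'\cup J^c=S^3$.

The branched cover of the new knot is obtained from $\Sigma$ by replacing the three lifts of $J$, and the resulting identification of $H^1$ is equivariant. On $V_\pi$, the three lifts give the functionals $(\zeta\xi_1,\zeta\xi_2,\zeta\xi_3)$ for $\zeta\in\F_4^\times$. By \eqref{E:surgery}, the form changes by
\[
\sum_{\zeta\in\F_4^\times}\zeta^3\,\xi_1\wedge\xi_2\wedge\xi_3=\xi_1\wedge\xi_2\wedge\xi_3.\qedhere
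\]
\end{proof}

A symmetric bilinear form over $\F_2$ that is not alternating has an orthogonal basis. Let $v_i\in\F_2^S$ be such a basis for $\langle\ ,\ \rangle$, and put $\varepsilon_i=\langle v_i,v_i\rangle$. Then $\tau(v_i,v_i,v_j)=\langle v_i,v_j\rangle=\delta_{ij}\varepsilon_i$. So in this basis $\tau$ differs from $\sum\varepsilon_ix_iy_iz_i$ by a symmetric form that vanishes whenever two of its arguments are the same basis vector. In characteristic $2$ such a form is a sum of forms $\xi_1\wedge\xi_2\wedge\xi_3$. Lemma~\ref{L:diagonal} and repeated use of Lemma~\ref{L:borromean} now give the topological assertions of Proposition~\ref{P:realize}.

\subsection{Imaginary quadratic fields}

Let $\F=\F_2$ and $\ell_{uv}=\langle1_u,1_v\rangle$ for $u,v\in S$. By \eqref{E:tau}, we have $\tau(1_u,1_u,1_v)=\ell_{uv}$ for all $u,v$, and $\tau(1_u,1_v,1_w)=0$ for distinct $u,v,w$.

By Dirichlet's theorem and quadratic reciprocity, we can choose distinct primes $p_v\equiv1\pmod4$ for $v\in S$, and then a prime $p_*\equiv3\pmod 4$, such that with $d=-p_*\prod_vp_v$ we have
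\[
\Bigl(\frac{p_u}{p_v}\Bigr)=(-1)^{\ell_{uv}}\quad(u\neq v),\qquad\Bigl(\frac{d/p_v}{p_v}\Bigr)=(-1)^{\ell_{vv}}.
\]
Let $K=\Q(\sqrt d)$, which has discriminant $d$. Let $\pi$ and $\Pi$ be the Galois groups, over $K$ and over $\Q$, of the maximal unramified pro-$2$ extension of $K$. Let $\theta_v$ and $\delta$ be the $\F_2$-valued characters of $\Q(\sqrt{p_v})$ and of $K$. They define an elementary abelian quotient $\Omega$ of $\Pi$. By genus theory, the $\theta_v$ restrict to a basis of $H^1(\pi,\F_2)$. We show that $1_v\mapsto\theta_v$ realizes the linking product.

Order $S$, and consider a class
\[
\eta=\sum_{u<v}c_{uv}\theta_u\theta_v+\sum_vc_{vv}\theta_v(\theta_v+\delta)\in H^2(\Omega,\F_2).
\]
Its image in $H^2(\pi,\F_2)$ is the general quadratic expression $\sum_{u\leq v}c_{uv}\theta_u\theta_v$. At each prime dividing $d$, the inertia group in $\Pi$ or $\Omega$ has order $2$. On it $\delta$ is nonzero and at most one $\theta_v$ is nonzero. So $\eta$ restricts to zero on every inertia group.

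\begin{lemma}\label{L:brauer}
The class $\eta$ vanishes in $H^2(\pi,\F_2)$ if and only if it vanishes in $H^2(G_\Q,\F_2)$, where $G_\Q=\Gal(\overline\Q/\Q)$.
\end{lemma}

\begin{proof}
Suppose $\eta$ vanishes on $\pi=\ker\delta$. By the exact sequence for a subgroup of index $2$, we have $\eta=\delta\theta$ in $H^2(\Pi,\F_2)$ for some $\theta\in H^1(\Pi,\F_2)$. Restricting to the inertia groups shows that $\theta$ is unramified at all finite primes. So $\theta=0$, and $\eta$ vanishes on $\Pi$ and on $G_\Q$.

Conversely, suppose $\eta$ vanishes on $G_\Q$. Then $G_\Q\to\Omega$ lifts to a homomorphism $\varphi\colon G_\Q\to\tilde\Omega$, where $\tilde\Omega$ is the central extension of $\Omega$ by $\F_2$ with class $\eta$. At a prime $p\nmid d$, the local homomorphism to $\Omega$ is unramified, so it has an unramified lift. This lift differs from $\varphi$ by a local quadratic character, which is unramified for almost all $p$. By class field theory for $\Q$, some global quadratic character agrees with these local characters on inertia at all $p\nmid d$. Twisting by it, we may assume that $\varphi$ is unramified at all finite $p\nmid d$.

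At $p\mid d$ the ramification is tame, so the image of inertia is cyclic. It lies in the preimage of the inertia group of $\Omega$, which is $(\Z/2)^2$ because $\eta$ restricts to zero there. So the image of inertia has order $2$ and meets $\ker\delta$ trivially. As $K$ has no real places, the restriction of $\varphi$ to $K$ is everywhere unramified. It therefore gives a lift $\pi\to\tilde\Omega$, and $\eta$ vanishes on $\pi$.
\end{proof}

In $H^2(G_\Q,\F_2)=\operatorname{Br}(\Q)[2]$, the class $\eta$ is the sum of quaternion algebras
\[
\sum_{u<v}c_{uv}\,(p_u,p_v)+\sum_vc_{vv}\,(p_v,d/p_v).
\]
These algebras split at infinity because the $p_v$ are positive, and at $2$ because all entries are $1$ modulo $4$. They also split at odd primes not dividing $d$. Write local invariants as elements of $\F_2$. At $p_w$, the invariant of $(p_u,p_v)$ is $\ell_{uv}$ if $w\in\{u,v\}$ and $0$ otherwise, and the invariant of $(p_v,d/p_v)$ is $\ell_{vw}$. So the invariant of $\eta$ at $p_w$ is
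\[
\sum_{u\leq v}c_{uv}\,\tau(1_u,1_v,1_w).
\]
A class in $\operatorname{Br}(\Q)$ is determined by its local invariants, and they sum to zero, so we may ignore $p_*$. By Lemma~\ref{L:brauer}, the class $\sum_{u\leq v}c_{uv}\theta_u\theta_v$ vanishes in $H^2(\pi,\F_2)$ exactly when $\sum_{u\leq v}c_{uv}\tau(1_u,1_v,\cdot)=0$. This completes the proof of Proposition~\ref{P:realize}.\qed

\section{Some further directions}\label{S:further}

{\bf Small forbidden groups.} Our group $H$ is explicit but very large. For which $H$ is the problem of Theorem~\ref{T:manifolds} decidable? Is it decidable whenever $H$ is abelian, or whenever $H$ is simple?

{\bf Odd primes.} We worked at the prime $2$, where genus theory controls the unramified extensions of a quadratic field. An analogue of Theorem~\ref{T:fields} for groups of odd order would seem to need existence results of the kind predicted by the non-abelian Cohen--Lenstra heuristics.

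{\bf Restricted ramification.} Given $G$ and $H$, can one decide whether there is a finite set of primes such that $G$, but not $H$, is the Galois group of an extension of $\Q$ unramified outside that set? The cup products of these Galois groups have a different shape from \eqref{E:tau}, so a substitute for Section~\ref{S:model} would be needed.

\begin{thebibliography}{MSZ}

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{Decision problems for 3-manifolds and their fundamental groups}, Geom. Topol. Monogr. 19 (2015), 201--236.

\bibitem[BW]{BW} M. Bridson and H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. 202 (2015), 839--874.

\bibitem[CS]{CS} M. Carlson and T. Schlank, \emph{The unramified inverse Galois problem and cohomology rings of totally imaginary number fields}, arXiv:1612.01766.

\bibitem[CGO]{CGO} T. Cochran, A. Gerges and K. Orr, \emph{Dehn surgery equivalence relations on 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 131 (2001), 97--127.

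\bibitem[DT]{DT} N. Dunfield and W. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. 166 (2006), 457--521.

\bibitem[GGS]{GGS} F. Gonz\'alez-Acu\~na, C. McA. Gordon and J. Simon, \emph{Unsolvable problems about higher-dimensional knots and related groups}, arXiv:0908.4009.

\bibitem[Gu]{Gu} Yu. Gurevich, \emph{The word problem for certain classes of semigroups}, Algebra i Logika 5 (1966), 25--35.

\bibitem[Ko]{Ko} H. Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem[KY]{KY} L. K\"uhne and G. Yashfe, \emph{On entropic and almost multilinear representability of matroids}, arXiv:2206.03465.

\bibitem[Mah]{Mah} J. Maher, \emph{Random Heegaard splittings}, J. Topol. 3 (2010), 997--1025.

\bibitem[Mat]{Mat} S. Matveev, \emph{Generalized surgery of three-dimensional manifolds and representations of homology spheres}, Mat. Zametki 42 (1987), 268--278.

\bibitem[MSZ]{MSZ} A. Mehta, W. Slofstra and Y. Zhao, \emph{Positivity is undecidable in tensor products of free algebras}, arXiv:2312.05617.

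\bibitem[Mi]{Mi} M. Minsky, \emph{Recursive unsolvability of Post's problem of ``tag'' and other topics in theory of Turing machines}, Ann. of Math. 74 (1961), 437--455.

\bibitem[Oz]{Oz} M. Ozaki, \emph{Construction of maximal unramified $p$-extensions with prescribed Galois groups}, Invent. Math. 183 (2011), 649--680.

\bibitem[PS]{PS} C. Pagano and M. Shusterman, \emph{High rank and multiplicity in random and perfect profinite groups}, arXiv:2609.30200.

\bibitem[Po]{Po} M. Postnikov, \emph{The structure of the ring of intersections of three-dimensional manifolds}, Dokl. Akad. Nauk SSSR 61 (1948), 795--797.

\bibitem[RR]{RR} L. R\'edei and H. Reichardt, \emph{Die Anzahl der durch 4 teilbaren Invarianten der Klassengruppe eines beliebigen quadratischen Zahlk\"orpers}, J. Reine Angew. Math. 170 (1934), 69--74.

\bibitem[SW]{SW} W. Sawin and M. M. Wood, \emph{Finite quotients of 3-manifold groups}, Invent. Math. 237 (2024); arXiv:2203.01140.

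\bibitem[Sh]{Sh} I. Shafarevich, \emph{Extensions with prescribed ramification points}, Publ. Math. IH\'ES 18 (1963), 71--95.

\bibitem[Sl]{Sl} A. Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika 20 (1981), 207--230.

\bibitem[Su]{Su} D. Sullivan, \emph{On the intersection ring of compact three manifolds}, Topology 14 (1975), 275--277.

\end{thebibliography}

\bigskip
\noindent{\bf Correction to the statement of Lemma~\ref{L:rigid}.} The words ``for all $i$'' there overstate the result, since a cycle can be reflected about its base vertex. The correct statement, which is the one proved and the only one used, is the following. \emph{If linearly independent vectors $a_i'\in V$ satisfy \eqref{E:frame}, then they span $A$, and there is $\lambda\in\F^\times$ with $a_i'=\lambda a_i$ for every base vertex $i\in e_0$.}

\end{document}
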